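\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Growth of Sobolev norms for gravity waves]{Rectification and growth of
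Sobolev norms for periodic gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small periodic waves on the free surface of a two-dimensional
irrotational ideal fluid, under gravity and without surface tension. We prove
that still water is Lyapunov unstable in all Sobolev spaces of high order, for
every finite or infinite depth: smooth data of size $\e$ can reach size $1/\e$
while the surface stays nearly flat. In infinite depth an amplification by a
factor $A$ occurs within time $O(\e^{-3}\log A)$. Hence the time scale $\e^{-3}$
in the stability estimate of Berti, Feola and Pusateri is optimal.

The instability is caused by rectification. A suitably tuned pair of weakly
nonlinear waves generates, at third order, a non-oscillatory surface current with
stagnation points. This current compresses the surface and amplifies short waves.
\end{abstract}

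\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec-intro}

This paper is devoted to the long time behaviour of small periodic gravity waves.
Nonlinear interactions among such waves are expected to carry energy towards short
scales, an expectation on which the theory of ocean wave turbulence is built. For
an individual solution this transfer is measured by the growth of Sobolev norms.

Let $\T=\mathbb R/2\pi\mathbb Z$, and let the fluid fill the region
$\{x\in\T,\ -h<y<\eta(t,x)\}$, where $0<h\le\infty$. The velocity is the gradient
of a periodic harmonic function $\varphi$, with $\varphi_y=0$ on $y=-h$, or
$\nabla\varphi\to0$ as $y\to-\infty$ if $h=\infty$. Put $\psi=\varphi|_{y=\eta}$
and $G_h(\eta)\psi=(\varphi_y-\eta_x\varphi_x)|_{y=\eta}$. With gravity normalized
to $1$, the conditions on the free surface become \cite{Zak,CS}
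\begin{equation}\label{WW}
\left\{
\begin{aligned}
&\eta_t=G_h(\eta)\psi,\\
&\psi_t=-\eta-\frac12\psi_x^2
 +\frac{(G_h(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)} .
\end{aligned}
\right.
\end{equation}
We abbreviate this as $U_t=\cF(U)$, with $U=(\eta,\psi)$. The elevation $\eta$ has
zero mean and $\psi$ is taken modulo constants. The vertical and horizontal
velocities at the surface, and the Taylor coefficient, are
\[
B=\frac{G_h(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x,\qquad
\fa=1+B_t+VB_x .
\]

Local well-posedness in Sobolev spaces is due to Wu \cite{Wu97} and Lannes
\cite{L05}; see also \cite{ABZ}. On the line, small localized data give global
solutions in infinite depth, as shown by Ionescu and Pusateri \cite{IP} and by
Alazard and Delort \cite{AD}. On the circle there is no dispersive decay. Cubic
energy estimates control data of size $\e$ for times of order $\e^{-2}$, see
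\cite{HIT}. Dyachenko and Zakharov \cite{DZ} and Craig and Worfolk \cite{CW}
found that for $h=\infty$ the quartic normal form is integrable. On this basis
Berti, Feola and Pusateri \cite{BFP} proved that, for $h=\infty$ and large $s$,
data of size $\e$ satisfy
\begin{equation}\label{BFP-est}
\|(\eta,\psi)(t)\|_{H^s}+\|(V,B)(t)\|_{H^{s-1/2}}\le C\e
\qquad\text{for }0\le t\le c\,\e^{-3}.
\end{equation}
Related estimates are due to Wu \cite{Wu20} and to Deng, Ionescu and Pusateri
\cite{DIP}. With surface tension, and for almost all values of the parameters,
such bounds last for times $\e^{-n}$ with arbitrary $n$ \cite{BD,BMM}. For pure
gravity waves it has remained open, to our knowledge, whether \eqref{BFP-est}
extends to a longer time scale, and even whether the rest state is Lyapunov stable
in Sobolev spaces of high order.

Arbitrarily large growth from small data was obtained for the cubic Schr\"odinger
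equation in \cite{CKSTT}. For free surface flows with vorticity, Hu, Luo and Yao
\cite{HLY} proved fast growth of the vorticity gradient. The results closest to
ours are those of Maspero and Murgante \cite{MM}, on a quasilinear fractional
Schr\"odinger equation, and of Langella, Maspero, Murgante and Terracina
\cite{LMMT}, on gravity waves with certain nonzero constant vorticities. In these
works a \emph{quadratic} interaction of two low modes creates a transport field
which pushes energy to high frequencies, and we owe this general scenario to them.
For irrotational waves the quadratic transport field is constant in space (see
Proposition \ref{prop-first}), so it causes no growth.

Our starting point is the analysis of weakly nonlinear surface waves in
magnetohydrodynamics by Secchi and Yuan \cite{SY}, which builds on Pierre and
Coulombel \cite{PC}. There the solution is expanded in powers of the amplitude, and
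solvability conditions are obtained by testing the equations against decaying
solutions of a dual problem. These conditions force the oscillations to generate a
non-oscillatory field, a phenomenon called \emph{rectification} \cite{Marcou}. In
\cite{SY} this field vanishes for the first corrector and appears in the second.

We show that the nonuniform part of the mean surface current of \eqref{WW} behaves
in the same way, and we use it to prove instability. The new points are the
following. Two waves travelling in the same direction, with wave numbers $1$ and
$4$, rectify at third order into a current of wave number $2$. If their amplitudes
are in the ratio $2:1$, this current travels at the speed of the Stokes drift, so
it traps particles and compresses the surface exponentially. Finally, the tuning
survives long enough for the compression to become large. The cubic current may be
seen as a five-wave interaction in which two waves are very short. Five-wave
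coefficients were computed in \cite{DLZ}, but we do not use those formulas. The
last step, which converts a large Lagrangian deformation into growth of norms by
means of a short wave, follows an idea used for the Euler equations by Bourgain and
Li \cite{BL} and by Alazard and Said \cite{AS}.

The rest of this section fixes the setting and states the theorem. Section
\ref{sec-cascade} derives the cascade of equations for the waves and for the
surface particles. The leading amplitude is controlled in Section
\ref{sec-leading}, and the rectified current is computed in Section
\ref{sec-rect}. Section \ref{sec-short} deals with the short waves and concludes
the proof. Two lemmas are proved in the appendices.

\subsection{Settings and initial data of the surface}

\subsubsection{Functional spaces}
We write $\widehat f_k=\frac1{2\pi}\int_\T fe^{-ikx}dx$ and
\[
\|f\|_{L^2}^2=\sum_k|\widehat f_k|^2,\qquad
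\|f\|_\sigma^2=\sum_{k\ne0}|k|^{2\sigma}|\widehat f_k|^2,\qquad
\|U\|_\sigma=\|\eta\|_\sigma+\|\psi\|_\sigma .
\]
The same notation is used for sequences indexed by $k\neq0$. Smooth means
$C^\infty$.

\subsubsection{The Cauchy problem}
The energy and the momentum
\[
\cE_h=\frac1{2\pi}\int_\T\big(\eta^2+\psi\,G_h(\eta)\psi\big)dx,\qquad
\cP=\frac1\pi\int_\T\eta\psi_x\,dx
\]
are conserved. We use the following standard results, valid for $0<h\le\infty$.

\begin{enumerate}
\item[(P1)] Smooth data with $h+\eta>0$ and $\fa>0$ give a unique smooth local
solution. It continues as a smooth solution as long as $\|U\|_{10}$ is bounded and
$h+\eta$ and $\fa$ have positive lower bounds \cite{Wu97,L05,L13,ABZ}.

\item[(P2)] For $\sigma\ge3$ the map $(\eta,\psi)\mapsto G_h(\eta)\psi$ is analytic
from $\{\eta\in H^\sigma:\eta>-h\}\times H^\sigma$ to $H^{\sigma-1}$. Its
derivative with respect to $\eta$ in the direction $\zeta$ is
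$-G_h(\eta)(B\zeta)-(V\zeta)_x$. If $U$ is a solution and $\dot U=(\dot\eta,\dot\psi)$
satisfies $\dot U_t=d\cF(U)\dot U+(f_1,f_2)$, then $\zeta=\dot\eta$ and
$\phi=\dot\psi-B\dot\eta$ satisfy
\begin{equation}\label{lin}
\zeta_t+(V\zeta)_x-G_h(\eta)\phi=f_1,\qquad \phi_t+V\phi_x+\fa\zeta=f_2-Bf_1 .
\end{equation}
See \cite{L05,L13,BMV}.

\item[(P3)] For smooth $\eta>-h$ the operator $G_h(\eta)-|D|$ maps every Sobolev
space to every other one, with bounds depending on Sobolev norms of $\eta$ and on
a lower bound for $h+\eta$ \cite{BM,BBHM}.
\end{enumerate}

Large depths are compared with infinite depth by the next lemma, proved in
Appendix \ref{app-depth}.

\begin{Lem}\label{lem-depth}
Let $\sigma\ge3$, $h\geq3$, and let $\|\eta\|_\sigma$ be small in terms of $\sigma$
only. Then
$\|G_h(\eta)\psi-G_\infty(\eta)\psi\|_{\sigma-1}\le C_\sigma e^{-2h}\|\psi\|_\sigma$.
\end{Lem}

\subsubsection{The frequencies}
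Set $\omega_k=|k|^{1/2}$ and $u_k=\widehat\eta_k+i\omega_k\widehat\psi_k$ for
$k\ne0$, so that
\[
\eta=\re\sum_k u_ke^{ikx},\qquad \psi=\im\sum_k\omega_k^{-1}u_ke^{ikx},\qquad
\cP=\sum_k k\omega_k^{-1}|u_k|^2 .
\]
Let $\cH=\cE_\infty$. In infinite depth \eqref{WW} reads
$\partial_tu_k=-i\omega_k\partial_{\bar u_k}\cH$, and the quadratic part of $\cH$
is $\cH_2=\sum|u_k|^2$. We shall excite the modes in $S=\{1,4\}$. Note that
$\omega_4=2\omega_1$, whereas $4\ne2\cdot1$.

\subsubsection{Initial surface}
For a small $\delta>0$ the reference data are
\begin{equation}\label{data}
\eta_0=\delta(2\cos x+\cos4x),\qquad \psi_0=\delta\big(2\sin x+\tfrac12\sin4x\big).
\end{equation}
Equivalently $u_1=2\delta$, $u_4=\delta$, and all other modes vanish.

\subsubsection{Notation for profiles}\label{sec-profiles}
Write $z_k^+=z_k$ and $z_k^-=\bar z_k$. A monomial
$\sn=z_{k_1}^{e_1}\cdots z_{k_n}^{e_n}$ has \emph{wave number}
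$\kappa(\sn)=\sum e_jk_j$ and \emph{frequency} $\omega(\sn)=\sum e_j\omega_{k_j}$.
It is \emph{resonant} if $\omega(\sn)=0$. A \emph{profile} of degree $n$ is a sum
\[
P(z;x)=\sum_\sn[P]_\sn\,\sn\,e^{i\kappa(\sn)x},\qquad
|[P]_\sn|\le C\max_j|k_j|^C,
\]
over monomials of degree $n$. Thus $P$ is a polynomial in $E_k=z_ke^{ikx}$ and
$\bar E_k$, and we also write monomials in these variables. Real profiles that do
not depend on $x$ are called Hamiltonians. Maps between sequences are identified
with profiles through Fourier series.

Profiles are stable under products, conjugation, differentiation and substitution,
and Hamiltonians are stable under Poisson brackets. For every profile of degree $n$
there is $m$ such that
\begin{equation}\label{tame}
\|P(z;\cdot)\|_{H^\sigma}\le C_\sigma\|z\|_{\sigma+m}^n\qquad\text{for all }\sigma\ge0,
\end{equation}
and the associated multilinear map obeys the corresponding bound. The symbol $O(n)$
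denotes a formal series of profiles of degree at least $n$. By (P2) and translation
invariance, the Taylor coefficients of $\cH$, $V$ and $B$ in infinite depth are
profiles.

\subsection{The main result}

\begin{Thm}\label{thm-main}
There is an absolute constant $s_0$ with the following property. Let $s\ge s_0$ and
$0<h\le\infty$. Then there exist $C,\e_0>0$, depending only on $s$ and $h$, such
that for all $0<\e\le\e_0$ and $2\le A\le\e^{-2}$ the system \eqref{WW} has a
smooth solution $U$ on an interval $[0,T]$ with these properties:
\begin{itemize}
\item $\|U(0)\|_{s+1/2}\le\e$ and $\|U(T)\|_s\ge A\e$;
\item $\|U(t)\|_5\le\e$ for all $t\in[0,T]$;
\item $T\le C\e^{-3}\log A$ if $h=\infty$, and
$T\le C\e^{-3}|\log\e|^{3s}\log A$ if $h<\infty$.
\end{itemize}
\end{Thm}

\begin{Rem}
The norm in \eqref{BFP-est} dominates $\|U\|_s$, and for small data it is dominated
by $\|U\|_{s+1/2}$. So the growth takes place in the norm in which the problem is
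well posed. The choice $A=\e^{-2}$ gives growth from $\e$ to $1/\e$, hence Lyapunov
instability of the rest state. A large fixed $A$ shows that \eqref{BFP-est} cannot
hold, with a fixed constant $C$, on any time scale $T_\e$ with
$\e^3T_\e\to\infty$. Our solutions also solve the three-dimensional problem on
$\T^2$, which is therefore unstable too.

We do not prove blow-up, or the existence of one solution with unbounded norm. The
constant $s_0$ is large and we do not compute it.
\end{Rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The weakly nonlinear cascade}\label{sec-cascade}

This section contains identities between formal series for the infinite depth
problem. Their use for exact solutions is justified in Sections \ref{sec-leading}
and \ref{sec-compression}.

\subsection{The fast problem}
Let $\cL_0$ be the derivative along the linear flow. It multiplies a monomial $\sn$
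by $-i\omega(\sn)$. At each order we have to solve $\cL_0P=R$.

\begin{Lem}\label{lem-fast}
Let $R$ be a profile of degree at most $5$. The equation $\cL_0P=R$ is solved by a
profile if and only if $R$ contains no resonant monomial. There is then a unique
solution without resonant monomials, and it is real if $R$ is real.
\end{Lem}

\begin{proof}
We must take $[P]_\sn=i[R]_\sn/\omega(\sn)$, and only the polynomial bound needs
proof. The number $\omega(\sn)$ is an algebraic integer of degree at most $32$,
whose conjugates are bounded by $5\max_j\omega_{k_j}$. If it is nonzero, the
product of its conjugates is a nonzero integer. Hence
$|\omega(\sn)|\ge(5\max_j\omega_{k_j})^{-31}$.
\end{proof}

\subsection{The amplitude equations}
There is no resonant cubic Hamiltonian, because
$\omega_{k_1}+\omega_{k_2}>\omega_{k_1+k_2}$. We apply three Lie transforms,
generated by Hamiltonians of degrees $3$, $4$ and $5$ given by Lemma
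\ref{lem-fast}. This produces a formal symplectic map $u=\Psi(z)=z+O(2)$, whose
homogeneous terms are profiles, such that
\begin{equation}\label{NF}
\cH\circ\Psi=\cH_2+K_4+K_5+O(6),\qquad \cP\circ\Psi=\cP .
\end{equation}
Here $K_n$ is a Hamiltonian of degree $n$ made of resonant monomials. The quartic
term is known.

\begin{Thm}[\cite{DZ,CW}; see also \cite{BFP}]\label{thm-ZD}
With $I_k=|z_k|^2/\omega_k$,
\[
K_4=\frac14\sum_{k\ne0}|k|^3\big(I_k^2-2I_kI_{-k}\big)
+\sum_{jk>0,\ |j|<|k|}|k|\,j^2\,(I_k-I_{-k})\,I_j .
\]
\end{Thm}

(In \cite{BFP} the variables are $(\pi/\omega_k)^{1/2}z_k$ and the Hamiltonian is
$\pi\cH$.) Thus $\cH_2+K_4$ rotates $z_k$ with frequency
$\omega_k+\partial_{I_k}K_4$. If only $I_1$ and $I_4$ are nonzero, then
\[
\partial_{I_1}K_4=\tfrac12I_1+4I_4,\qquad
\partial_{I_4}K_4=4I_1+32I_4,\qquad
\partial_{I_{-1}}K_4=-I_1-4I_4 .
\]
The data \eqref{data} correspond to $I_1=4\delta^2$ and $I_4=\delta^2/2$. For these
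values the three frequencies are
\begin{equation}\label{Omega}
\Omega_1=1+4\delta^2,\qquad \Omega_4=2+32\delta^2,\qquad \Omega_{-1}=1-6\delta^2 .
\end{equation}
About $K_5$ we need only the following fact, proved in Appendix \ref{app-alg}.

\begin{Lem}\label{lem-K5}
Let $\sm=z_1^3\bar z_4\bar z_{-1}$. There is $\gamma\in\mathbb C$ such that
$K_5=2\re(\gamma\sm)+K_5'$, where every monomial of $K_5'$ has at least two factors
with index outside $S$.
\end{Lem}

\subsection{The surface particles}
Let $\cL$ be the derivative along the Hamiltonian vector field of $\cH_2+K_4+K_5$.
Through $u=\Psi(z)$ we regard $\eta$, $V$ and $B$ as series of profiles in $z$. A
surface particle obeys $\frac{d}{dt}X=V(X)$. We write $X=Y+\xi(z;Y)$, where the mean
position $Y$ moves with a drift velocity $b(z;Y)$. This leads to
\begin{equation}\label{particle}
b\,(1+\xi_Y)+\cL\xi=V(z;Y+\xi)+O(4),\qquad
\xi=\xi_1+\xi_2+\xi_3,\quad b=b_1+b_2+b_3,
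\end{equation}
where the last term is expanded by Taylor's formula, and subscripts denote degrees.
At degree $n$ the equation is $b_n+\cL_0\xi_n=R_n$, with $R_n$ a real profile
determined by the previous steps. We let $b_n$ be the resonant part of $R_n$ and
obtain $\xi_n$ from Lemma \ref{lem-fast}. Clearly $b_1=0$. The rectified currents
$b_2$ and $b_3$ are computed in Section \ref{sec-rect}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Solving the cascade: the leading amplitude}\label{sec-leading}

The profiles of Section \ref{sec-cascade} lose derivatives. This will do no harm,
since in the proof of Theorem \ref{thm-main} we may stop as soon as $\|U\|_s$
reaches $\delta^{-1}$. We assume from now on that
\begin{equation}\label{H1}\tag{H1}
s\ge s_0,\qquad 0<\delta\le\delta_0(s),\qquad 3\log(1/\delta)\le h\le\infty .
\end{equation}
In this section and the next, constants depend only on $s$.

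\subsection{Preliminaries}

\begin{Lem}\label{lem-apriori}
Let $U$ be a smooth solution with $\cE_h\le10\delta^2$. At every time at which
$\|U\|_s\le\delta^{-1}$, we have $\frac12\le\fa\le2$ and
\begin{equation}\label{u-small}
\|u\|_\sigma\le C\delta^{0.99}\qquad\text{for }0\le\sigma\le(s-1)/200 .
\end{equation}
In particular the solution can be continued as long as $\|U\|_s\le\delta^{-1}$.
\end{Lem}

\begin{proof}
Since $G_h(\eta)\ge0$, we have $\|\eta\|_0\le C\delta$. By interpolation $\eta$ is
small in $C^1$. The trace theorem in the strip $\eta-1<y<\eta$ then gives
$\|\psi\|_{1/2}^2\le C\int\psi G_h(\eta)\psi\,dx\le C\delta^2$. So
$\|u\|_0\le C\delta$ and $\|u\|_{s-1/2}\le C\delta^{-1}$, which yields
\eqref{u-small}.

By Lemma \ref{lem-depth}, the operators $G_h(\eta):H^\sigma\to H^{\sigma-1}$ are
bounded uniformly in $h$ for $3\le\sigma\le5$. Computing $B_t$ from \eqref{WW} and
the derivative formula in (P2), we get $|\fa-1|\le C\|U\|_5$. The last claim follows
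from (P1).
\end{proof}

The data \eqref{data} have $\cE_h=5\delta^2+O(\delta^3)$. We consider the
corresponding solution on an interval $[0,T]$ such that
\begin{equation}\label{H2}\tag{H2}
\sup_{0\le t\le T}\|U(t)\|_s\le\delta^{-1},\qquad
T\le c_*\delta^{-3}\log(1/\delta),
\end{equation}
where $c_*>0$ is an absolute constant chosen below. Let $\Theta$ be the Taylor
polynomial of degree $4$ of $\Psi^{-1}$. Set $z(t)=\Theta(u(t))$, and let $w(t)$ be
the sequence obtained from $z(t)$ by deleting the modes in $S$.

For each fixed $\sigma$, \eqref{tame} and \eqref{u-small} give
$\|z\|_\sigma\le C\delta^{0.99}$ when $s$ is large in terms of $\sigma$. We use
estimates of this kind finitely many times, always with values of $\sigma$ that are
absolute constants, and $s_0$ is chosen large enough for all of them. With this
understanding, $O(\delta^p)$ stands for a bound in whichever fixed Sobolev norm is
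needed.

After truncation, the formal identities of Section \ref{sec-cascade} hold up to
finitely many profiles of higher degree. The Taylor remainders of $\cF$ and $\cH$
are controlled by (P2). By Lemma \ref{lem-depth} and \eqref{H1}, passing from depth
$h$ to infinite depth changes $\cF$, $V$, $B$ and the energy by $O(\delta^6)$. Thus
\eqref{NF} gives
\begin{gather}
\partial_tz_k=-i\big(\omega_k+\partial_{I_k}K_4\big)z_k
 -i\omega_k\partial_{\bar z_k}K_5+r_k,\qquad r=O(\delta^{4.95}),\label{z-eq}\\
\cH_2(z)=\cE_h(U)+O(\delta^{3.96}),\qquad
\cP(z)=\cP(u)+O(\delta^{3.96}).\label{z-cons}
\end{gather}
At $t=0$, the quadratic part of $\Theta(u)$ contains only the wave numbers
$\pm2,\pm3,\pm5,\pm8$. Hence
\begin{equation}\label{z-init}
z_1(0)=2\delta+O(\delta^3),\qquad z_4(0)=\delta+O(\delta^3),\qquad w(0)=O(\delta^2).
\end{equation}

\subsection{Persistence of the two waves}

\begin{Prop}\label{prop-leading}
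Under \eqref{H1} and \eqref{H2} we have, on $[0,T]$,
\begin{gather}
w=O(\delta^{1.75}),\qquad |z_1|^2=4\delta^2+O(\delta^{3.5}),\qquad
|z_4|^2=\delta^2+O(\delta^{3.5}),\label{moduli}\\
z_1=2\delta e^{-i\Omega_1t}+O(\delta^{1.4}),\qquad
z_4=\delta e^{-i\Omega_4t}+O(\delta^{1.4}),\label{phases}
\end{gather}
and $\|U(t)\|_5\le C\delta$.
\end{Prop}

\begin{proof}
Let $\cN=\sum_{k\notin S}I_k=\|w\|_{-1/4}^2$. By \eqref{z-init},
$\cN(0)=O(\delta^4)$. We work on a time interval on which $\cN\le\delta^{3.6}$, and
we improve this bound.

\smallskip
\noindent\textbullet~\emph{The moduli.}
By \eqref{tame} and \eqref{H2}, $\|z\|_{s-m}\le C\delta^{-4}$ for an absolute
constant $m$. Interpolation with $\|w\|_{-1/4}\le\delta^{1.8}$ gives
$w=O(\delta^{1.75})$ if $s_0$ is large. The conservation of energy and momentum,
with \eqref{z-cons} and \eqref{z-init}, now gives
\[
|z_1|^2+|z_4|^2=5\delta^2+O(\delta^{3.5}),\qquad
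|z_1|^2+2|z_4|^2=6\delta^2+O(\delta^{3.5}).
\]
This proves \eqref{moduli}. Consequently
$\omega_k+\partial_{I_k}K_4=\Omega_k+O(\delta^{3.5})$ for $k=1,4,-1$. A quartic term
containing a factor $w$ is $O(\delta^{2.97+1.75})$. So Lemma \ref{lem-K5} and
\eqref{z-eq} yield
\begin{align}
\partial_tz_k&=-i\Omega_kz_k+O(\delta^{4.5}),\qquad k=1,4,\label{zS}\\
\partial_tz_{-1}&=-i\Omega_{-1}z_{-1}-i\gamma z_1^3\bar z_4+O(\delta^{4.7}).
\label{zminus}
\end{align}

\smallskip
\noindent\textbullet~\emph{The other modes.}
The terms $\cH_2$ and $K_4$ do not contribute to $\frac d{dt}\cN$. The term
$2\re(\gamma\sm)$ contributes $2\im(\gamma\sm)$, and $r$ contributes
$O(\delta^{6.7})$.

Next consider $K_5'$. The function $\cN$ generates the simultaneous phase rotation
of all modes outside $S$. Therefore a monomial whose factors outside $S$ are
exactly $z_p\bar z_q$ contributes nothing. If these factors are exactly $z_pz_q$ or
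$\bar z_p\bar z_q$, resonance forces $\omega_p+\omega_q\le6$. There are finitely
many such monomials. Since $|z_1|,|z_4|\le3\delta$, their contribution is at most
$C_*\delta^3\cN$, where $C_*\ge1$ is an \emph{absolute} constant. The monomials with
at least three factors outside $S$ contribute $O(\delta^{1.98+5.25})$. Altogether,
\begin{equation}\label{N-eq}
\Big|\frac{d\cN}{dt}-2\im(\gamma\sm)\Big|\le C_*\delta^3\cN+C\delta^{6.7}.
\end{equation}

The term $\im(\gamma\sm)$ oscillates, because
$3\Omega_1-\Omega_4-\Omega_{-1}=-14\delta^2$ by \eqref{Omega}. Indeed, \eqref{zS} and
\eqref{zminus} give
\[
\frac d{dt}(\gamma\sm)=14i\delta^2\gamma\sm+i|\gamma|^2|z_1^3z_4|^2+O(\delta^{8.7}).
\]
Taking real parts,
\[
2\im(\gamma\sm)=-\frac1{7\delta^2}\frac d{dt}\re(\gamma\sm)+O(\delta^{6.7}).
\]
We insert this in \eqref{N-eq} and integrate. Since
$\delta^{-2}\sm=O(\delta^{3.75})$, we obtain
\[
\cN(t)\le C\delta^{3.75}+CT\delta^{6.7}+C_*\delta^3\int_0^t\cN\,dt' .
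\]
Choose $c_*=1/(20C_*)$. Gronwall's lemma and \eqref{H2} give
$\cN\le C\delta^{3.65}\log(1/\delta)\le\frac12\delta^{3.6}$ for small $\delta$. By
continuity, all the above estimates hold on $[0,T]$.

\smallskip
\noindent\textbullet~\emph{The phases.}
Integrating \eqref{zS} and using $T\delta^{4.5}\le C\delta^{1.4}$ proves
\eqref{phases}. Finally $u=z+O(\delta^{1.98})=O(\delta)$, so $\|U\|_5\le C\delta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The rectification phenomenon}\label{sec-rect}

We now compute the currents $b_2$ and $b_3$ in \eqref{particle}, and then determine
their effect on the exact solution.

\subsection{The solvability conditions}
Parametrize the surface by
\[
Z=Y+F,\qquad F=\xi+i\eta(z;Y+\xi)=F_1+F_2+F_3+O(4).
\]
Let $\cD=\cL+b\,\partial_Y$ be the material derivative. Recall that
$\eta_t+V\eta_x=B$ and $V_t+VV_x+\fa\eta_x=0$; the second identity says that the
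pressure is constant along the surface. With \eqref{particle}, they show that
$\cD Z=(V+iB)(z;Y+\xi)+O(4)$ and
\begin{equation}\label{dyn}
\re\big[(\cD^2Z+i)\,\overline{Z_Y}\big]=O(4).
\end{equation}

In infinite depth $\varphi_x-i\varphi_y$ is a holomorphic function of $x+iy$ that
decays as $y\to-\infty$. We test it against $e^{-im(x+iy)}$, for an integer $m\ge0$,
and apply Cauchy's theorem:
\[
\int_\T(V-iB)\,e^{-im(x+i\eta)}(1+i\eta_x)\,dx=0 .
\]
This is a form of the global relation of \cite{AFM}, and it plays the role of the
orthogonality condition of \cite{SY}. It holds for all $(\eta,\psi)$, hence at each
order of the Taylor expansion. After the substitution $x=Y+\xi$ it says that
\begin{equation}\label{moment}
\big[\,\cD\bar Z\ e^{-imF}(1+F_Y)\,\big]_\sn=0
\end{equation}
for every monomial $\sn$ of degree at most $3$ with wave number $\kappa(\sn)=m\ge0$.

From now on $E_k=z_ke^{ikY}$. At first order we have $\eta_1=\re\sum E_k$ and
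$V_1=\re\sum\operatorname{sgn}(k)\omega_kE_k$. Solving $\cL_0\xi_1=V_1$ gives
\begin{equation}\label{F1}
F_1=i\sum_{k>0}(E_k+\bar E_{-k}),\qquad
\cL_0\bar F_1=\sum_{k>0}\omega_k(\bar E_k-E_{-k}).
\end{equation}

\subsection{The first corrector}
For a quadratic monomial $\sn$ of wave number $m\ge0$, condition \eqref{moment} is
\begin{equation}\label{moment2}
\big[\,b_2+\cL_0\bar F_2+(\cL_0\bar F_1)(\partial_YF_1-imF_1)\,\big]_\sn=0 .
\end{equation}

\begin{Prop}\label{prop-first}
The quadratic current does not depend on $Y$. It is the Stokes drift
$b_2=\sum_{k\ne0}k\omega_k|z_k|^2$.
\end{Prop}

\begin{proof}
Let $\sn$ be resonant, so that $[\cL_0\bar F_2]_\sn=0$. By \eqref{F1}, a monomial of
the product in \eqref{moment2} has wave number $k-j$ and frequency
$\pm\omega_k\pm\omega_j$, with $j,k\geq1$. It can be resonant only if $j=k$. Hence
$b_2$ contains no monomial of positive wave number. Being real, it contains none of
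negative wave number either. For $m=0$, the resonant part of the product is
$-\sum_{k>0}k\omega_k(|z_k|^2-|z_{-k}|^2)$.
\end{proof}

We shall also need two coefficients of $F_2$. From \eqref{F1} we have
$\cL_0^2F_1=i\partial_YF_1$, so that
$\re(\cL_0^2F_1\,\overline{\partial_YF_1})=0$. Moreover $\cL_0b_2=0$. The quadratic
part of \eqref{dyn} therefore reduces to
\begin{equation}\label{dyn2}
\cL_0^2\re F_2+\partial_Y\im F_2=0 .
\end{equation}
For a given monomial $\sn$, put $p=[\re F_2]_\sn$ and $q=[\im F_2]_\sn$.

For $\sn=E_1^2$ the wave number and the frequency both equal $2$. Equations
\eqref{moment2} and \eqref{dyn2} give $p-iq=0$ and $-4p+2iq=0$. Hence $p=q=0$.

For $\sn=\bar E_1E_4$ the wave number is $3$ and the frequency is $1$. Keeping only
the modes in $S$, we have $\cL_0\bar F_1=\bar E_1+2\bar E_4$ and
$\partial_YF_1-3iF_1=2E_1-E_4$. So \eqref{moment2} and \eqref{dyn2} give
$-i(p-iq)=1$ and $-p+3iq=0$. Hence $q=1/2$ and $p=3i/2$. We conclude that
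\begin{equation}\label{F2}
[\bar F_2]_{\bar E_1^2}=0,\qquad [F_2]_{\bar E_1E_4}=p+iq=2i .
\end{equation}

\subsection{The second corrector}

\begin{Prop}\label{prop-second}
If $z_k=0$ for all $k\notin S$, then $b_3=4\re\big(\bar z_1^2z_4e^{2iY}\big)$.
\end{Prop}

\begin{proof}
The only resonant cubic monomials in the modes $1$ and $4$ are $\sn=\bar E_1^2E_4$
and its conjugate. We apply \eqref{moment} to $\sn$, with $m=2$, keeping only the
modes in $S$.

The terms of degrees $1$, $2$ and $3$ of $\cD\bar Z=b+\cL\bar F+b\bar F_Y$ are
\[
\bar E_1+2\bar E_4,\qquad b_2+\cL_0\bar F_2,\qquad b_3+\cL_0\bar F_3+R .
\]
Here $R$ comes from $b_2\partial_Y\bar F_1$ and from the action of $K_4$ on
$\bar F_1$, so it consists of monomials $|E_j|^2\bar E_k$. The terms of degrees $0$,
$1$ and $2$ of $e^{-2iF}(1+F_Y)$ are
\[
1,\qquad E_1-2E_4,\qquad \partial_YF_2-2iF_2+R',
\]
where $R'$ is quadratic in $E_1,E_4$ and contains no conjugate factor.

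We collect the coefficient of $\sn$ in the product. The degrees $(3,0)$ contribute
$[b_3]_\sn$, since $\sn$ is resonant and does not occur in $R$. The degrees $(2,1)$
contribute $-2[\cL_0\bar F_2]_{\bar E_1^2}$, which vanishes by \eqref{F2}. The
degrees $(1,2)$ contribute $(3i-2i)[F_2]_{\bar E_1E_4}=-2$. Therefore $[b_3]_\sn=2$.
\end{proof}

\subsection{Compression of the surface}\label{sec-compression}
Define the flow of the surface particles of an exact solution by
\[
\partial_tX(t,\alpha)=V(t,X(t,\alpha)),\qquad X(0,\alpha)=\alpha,\qquad
J=\partial_\alpha X>0 .
\]

\begin{Prop}\label{prop-compression}
Under \eqref{H1} and \eqref{H2}, the solution with data \eqref{data} satisfies
$J(T,\alpha_0)<2e^{-32\delta^3T}$ for some $\alpha_0\in\T$.
\end{Prop}

\begin{proof}
The map $\Xi(t,Y)=Y+\xi(z(t);Y)$ is a diffeomorphism, at distance $O(\delta^{0.99})$
from the identity in $C^2$. Write $X(t,\alpha)=\Xi(t,Y(t,\alpha))$. Up to
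$O(\delta^{3.96})$, $u$ equals the Taylor polynomial of degree $3$ of $\Psi$
evaluated at $z$. So \eqref{particle}, \eqref{z-eq} and Taylor's formula give
\[
\Xi_t+b(z(t);\cdot)\,\Xi_Y=V(t,\Xi)+O(\delta^{3.96})\qquad\text{in }C^1(\T).
\]
Hence $Y$ is the flow of a vector field which equals $b_2+b_3+O(\delta^{3.96})$ in
$C^1$.

By Proposition \ref{prop-first} and \eqref{moduli},
$b_2=12\delta^2+O(\delta^{3.5})$. The terms of $b_3$ that contain $w$ are
$O(\delta^{1.98+1.75})$. By \eqref{Omega} we have $\Omega_4-2\Omega_1=24\delta^2$.
Proposition \ref{prop-second} and \eqref{phases} thus give
\[
b_3=16\delta^3\cos(2Y-24\delta^2t)+O(\delta^{3.4}).
\]
This pattern moves with speed $12\delta^2$, which is the Stokes drift. That is the
reason for the ratio of amplitudes in \eqref{data}. The variable $y=Y-12\delta^2t$
therefore satisfies
\[
\partial_ty=16\delta^3\cos2y+g(t,y),\qquad \|g(t,\cdot)\|_{C^1}\le C\delta^{3.4}.
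\]
For a suitable $C'$, the interval $|y-\pi/4|\le C'\delta^{0.4}$ is invariant forward
in time. Choose $\alpha_0$ with $y(0,\alpha_0)=\pi/4$. Along this trajectory,
$\partial_t\log Y_\alpha=-32\delta^3+O(\delta^{3.4})$. Since $T\delta^{3.4}\to0$ and
$\Xi_Y\to1$ as $\delta\to0$, we get $J(T,\alpha_0)=(1+o(1))e^{-32\delta^3T}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The short waves}\label{sec-short}

\begin{Prop}\label{prop-short}
Assume \eqref{H1}. Let $U$ be a smooth solution on $[0,T]$, $T>0$, with
$\cE_h\le6\delta^2$ and $\sup_t\|U(t)\|_s<\delta^{-1}$. Suppose that
$J(T,\alpha_0)<\lambda\le1$ for some $\alpha_0$, and let $0<\rho\le1$. Then there is
a smooth solution $U'=(\eta',\psi')$ on an interval $[0,T']\subset[0,T]$ such that
\[
\eta'(0)=\eta(0),\qquad \|\psi'(0)-\psi(0)\|_{s+1/2}\le\rho,\qquad
\sup_{t\le T'}\|U'(t)-U(t)\|_5\le\delta,
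\]
and either $\|U'(T')\|_s=\delta^{-1}$ or
$\|\eta'(T')\|_s\ge\frac15\rho\lambda^{-s}$.
\end{Prop}

The proof occupies the next two subsections. The solution $U$ is fixed, constants
may depend on it, and an integer $M$ tends to infinity. Fix a real smooth function
$\chi$ with $\|\chi\|_{L^2}=1$, whose support lies in
$\{\alpha:J(T,\alpha)<\lambda\}$.

\subsection{The WKB ansatz}
For pairs we use the norm $|(\zeta,\phi)|=\|\zeta\|_{L^2}+\|\phi\|_{1/2}$. Solutions
of \eqref{lin} satisfy
\begin{equation}\label{energy}
|(\zeta,\phi)(t)|\le C|(\zeta,\phi)(0)|+C\int_0^t|(f_1,f_2-Bf_1)|\,dt',
\qquad 0\le t\le T .
\end{equation}
To see this, differentiate $\int(\fa\zeta^2+\phi|D|\phi)\,dx$. Then use (P3), the
bound $\fa\ge\frac12$, and the boundedness of $[|D|^{1/2},V]\partial_x$ from
$H^{1/2}$ to $L^2$.

Set $\tilde\zeta=J\,(\zeta\circ X)$, $\tilde\phi=\phi\circ X$ and
$\beta=\big((\fa\circ X)/J\big)^{1/2}$. If $G_h(\eta)$ is replaced by $-i\partial_x$,
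the homogeneous system \eqref{lin} becomes
\begin{equation}\label{model}
\tilde\zeta_t+i\tilde\phi_\alpha=0,\qquad \tilde\phi_t+\beta^2\tilde\zeta=0 .
\end{equation}
Define
\[
\theta=\int_0^t\beta\,dt',\qquad
\mu=\chi\,\Big(\frac{\beta}{\beta|_{t=0}}\Big)^{1/2}
\exp\Big(\frac i2\int_0^t\beta\,\theta_\alpha\,dt'\Big),
\]
so that $(\mu/\beta)_t+\mu_t/\beta=i\theta_\alpha\mu$. This transport equation
expresses the classical conservation of wave action \cite{BG}. We take
\begin{align*}
\tilde\phi^M&=M^{-1/2}e^{iM\alpha}\mu\cos(\sqrt M\theta),\\
\tilde\zeta^M&=-\beta^{-2}\tilde\phi^M_t
=e^{iM\alpha}\Big(\frac\mu\beta\sin(\sqrt M\theta)
 -M^{-1/2}\frac{\mu_t}{\beta^2}\cos(\sqrt M\theta)\Big).
\end{align*}
The second equation of \eqref{model} holds exactly. In the first one, the terms of
order $\sqrt M$ cancel, and
\[
\tilde\zeta^M_t+i\tilde\phi^M_\alpha
=e^{iM\alpha}\Big(\Big(\frac\mu\beta\Big)_t+\frac{\mu_t}\beta-i\theta_\alpha\mu\Big)
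\sin(\sqrt M\theta)+O(M^{-1/2})=O(M^{-1/2}).
\]

Let $(\zeta^M,\phi^M)$ be the corresponding functions of $(t,x)$. They have the
form $e^{iM\alpha(t,x)}g_M$, where $\alpha(t,\cdot)=X(t,\cdot)^{-1}$ and
$\partial_x^jg_M=O(M^{j/2})$. Since $\alpha_x>0$, integration by parts shows that
their Fourier coefficients with $k\le cM$ are $O((M+|k|)^{-n})$ for all $n$, if
$c>0$ is small. By (P3), $G_h(\eta)\phi^M+i\phi^M_x$ is then $O(M^{-n})$ for all
$n$. Thus $\re(\zeta^M,\phi^M)$ is bounded in the norm $|\cdot|$ and solves the
homogeneous system \eqref{lin} up to an error $O(M^{-1/2})$. Its initial value is
\[
\big(0,\ M^{-1/2}\chi\cos Mx\big)+O(M^{-1/2})\qquad\text{in the norm }|\cdot| .
\]

Let $\Pi$ be the projection onto the frequencies $|k|>M/\lambda$. At time $T$ we have
$\alpha_x>1/\lambda$ on the support of $\zeta^M$. The same integration by parts
shows that the coefficients of $\zeta^M(T)$ with $k\le M/\lambda$ are negligible.
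Therefore
\[
\|\Pi\re\zeta^M(T)\|_{L^2}^2=\frac12\|\zeta^M(T)\|_{L^2}^2+o(1)
=\frac1{4\pi}\int_\T
\frac{\chi^2\sin^2(\sqrt M\theta(T))}{(J\beta)(T)\,\beta(0)}\,d\alpha+o(1).
\]
On the support of $\chi$ we have $(J\beta)(T)\le\sqrt2$ and $\beta(0)\le\sqrt2$,
because $\fa\le2$ and $J(T)\le1$ there. Since $\theta(T)>0$, the Ces\`aro means in
$M$ of $\sin^2(\sqrt M\theta(T))$ tend to $\frac12$ at every point. So
$\frac1{2\pi}\int\chi^2\sin^2(\sqrt M\theta(T))\,d\alpha\ge\frac14$ for infinitely
many $M$. We keep only these values, for which
\begin{equation}\label{lower}
\|\Pi\re\zeta^M(T)\|_{L^2}\ge\tfrac14-o(1).
\end{equation}

\subsection{Exact solutions}
Let $a=\rho M^{-s}$, and let $U'$ be the solution with data
\[
\eta'(0)=\eta(0),\qquad \psi'(0)=\psi(0)+aM^{-1/2}\chi\cos Mx .
\]
As $M\to\infty$, $\|\psi'(0)-\psi(0)\|_{s+1/2}\to\rho/\sqrt2$ and
$\|\psi'(0)-\psi(0)\|_s\to0$. So for large $M$ we have $\cE_h(U')\le10\delta^2$ and
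$\|U'(0)\|_s<\delta^{-1}$. Let $T'$ be the first time in $[0,T]$ at which
$\|U'\|_s=\delta^{-1}$, and let $T'=T$ if there is none. By Lemma \ref{lem-apriori},
$U'$ is smooth on $[0,T']$.

Put $\dot U=U'-U$, and let $\mathbf e=(\zeta,\phi)$ be associated with $\dot U$ as
in (P2). Then $\|\dot U\|_0\le C|\mathbf e|$ and $\|\dot U\|_s\le2\delta^{-1}$. By
interpolation, $\|\dot U\|_5\le C|\mathbf e|^{3/4}$. The pair $\mathbf e$ solves
\eqref{lin} with $(f_1,f_2)=\cF(U')-\cF(U)-d\cF(U)\dot U$. As long as $|\mathbf e|$
is small, (P2) gives
\[
|(f_1,f_2-Bf_1)|\le C\|\dot U\|_5^2\le C|\mathbf e|^{3/2}.
\]
Since $|\mathbf e(0)|\le Ca$, estimate \eqref{energy} and a continuity argument show
that $|\mathbf e|\le Ca$ on $[0,T']$ for large $M$. In particular
$\|\dot U\|_5\le\delta$. Applying \eqref{energy} once more, we get
\[
\big|\mathbf e-a\re(\zeta^M,\phi^M)\big|\le Ca\,(M^{-1/2}+a^{1/2})=o(a)
\qquad\text{on }[0,T'].
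\]
If $\|U'(T')\|_s=\delta^{-1}$, there is nothing more to prove. Otherwise $T'=T$. As
$\eta(T)$ is smooth, $\|\Pi\eta(T)\|_{L^2}=o(a)$. By \eqref{lower},
\[
\|\eta'(T)\|_s\ge(M/\lambda)^s\|\Pi\eta'(T)\|_{L^2}
\ge\big(\tfrac14-o(1)\big)\rho\lambda^{-s}.
\]
This proves Proposition \ref{prop-short}. \qed

\subsection{Proof of Theorem \ref{thm-main}}
We choose the parameters as follows. If $h=\infty$, let $N=1$ and $\delta=c\e$,
where $c\in(0,1)$ is small in terms of $s$. If $h<\infty$, let
\[
\delta=\e|\log\e|^{-s},\qquad N=\lceil3h^{-1}\log(1/\delta)\rceil\le C|\log\e| .
\]
In both cases set
\[
\rho=\tfrac12\e N^{1-s},\qquad \lambda=(10A)^{-1/s},\qquad
T_0=\tfrac1{32}\delta^{-3}\log(2/\lambda).
\]
For small $\e$, \eqref{H1} holds with the depth $Nh$. Since $A\le\delta^{-2}$, we
also have $T_0\le c_*\delta^{-3}\log(1/\delta)$ provided that $s_0\ge1/c_*$.

Solve \eqref{WW} in depth $Nh$ with the data \eqref{data}. If the norm
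$\|\cdot\|_s$ of the solution reaches $\delta^{-1}$ during $[0,T_0]$, we stop at the
first such time. If it does not, then the solution exists on $[0,T_0]$ by Lemma
\ref{lem-apriori}. Proposition \ref{prop-compression} gives
$J(T_0,\alpha_0)<\lambda$, and we apply Proposition \ref{prop-short}. In either case,
using Proposition \ref{prop-leading} for the low norm, we obtain a smooth solution
$U^*=(\eta^*,\psi^*)$ on an interval $[0,T^*]\subset[0,T_0]$ with
\[
\|\eta^*(0)\|_{s+1/2}\le C\delta,\qquad
\|\psi^*(0)\|_{s+1/2}\le C\delta+\rho,\qquad
\sup_t\|U^*(t)\|_5\le C\delta,
\]
and such that
\begin{equation}\label{alternative}
\|U^*(T^*)\|_s=\delta^{-1}\qquad\text{or}\qquad
\|\eta^*(T^*)\|_s\ge2A\rho .
\end{equation}

The functions
\[
\eta(t,x)=N^{-1}\eta^*(\sqrt Nt,Nx),\qquad \psi(t,x)=N^{-3/2}\psi^*(\sqrt Nt,Nx)
\]
solve \eqref{WW} in depth $h$ on $[0,T]$, where $T=T^*/\sqrt N$. At corresponding
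times, $\|\eta\|_\sigma=N^{\sigma-1}\|\eta^*\|_\sigma$ and
$\|\psi\|_\sigma=N^{\sigma-3/2}\|\psi^*\|_\sigma$. By the choice of $\delta$, for
small $\e$,
\[
\|U(0)\|_{s+1/2}\le CN^{s-1/2}\delta+\tfrac12\e\le\e,\qquad
\sup_t\|U(t)\|_5\le CN^4\delta\le\e .
\]
In the first case of \eqref{alternative},
$\|U(T)\|_s\ge\delta^{-1}\ge\e^{-1}\ge A\e$. In the second,
$\|\eta(T)\|_s\ge2A\rho N^{s-1}=A\e$. Finally $T\le T_0\le C\delta^{-3}\log A$, which
is the stated bound. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{The five-wave resonances}\label{app-alg}

\begin{proof}[Proof of Lemma \ref{lem-K5}]
Every monomial of $K_5$ has wave number and frequency zero. For $j\in S$, let
$\ell_j$ be the number of its factors $z_j$ minus the number of its factors
$\bar z_j$.

If all five factors have index in $S$, then $\ell_1+4\ell_4=\ell_1+2\ell_4=0$. So
$\ell_1=\ell_4=0$, which is impossible in odd degree.

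Suppose that exactly one factor has index $p\notin S$. After conjugation we may
assume that it is $\bar z_p$. Then $p=\ell_1+4\ell_4$, and
$n=\omega_p=\ell_1+2\ell_4$ is a positive integer. Thus
\[
p=\pm n^2,\qquad \ell_1=2n-p,\qquad \ell_4=(p-n)/2,\qquad |\ell_1|+|\ell_4|\le4 .
\]
If $p=n^2$, then $n\ge3$ because $p\notin S$, and $|\ell_1|,|\ell_4|\ge3$. This is
excluded. If $p=-n^2$, then $\ell_1=n(n+2)$, which forces $n=1$ and
$(\ell_1,\ell_4)=(3,-1)$. The monomial is then $\sm$.
\end{proof}

\section{Proof of Lemma \ref{lem-depth}}\label{app-depth}

We may assume that $h<\infty$, that $|\eta|<1$, and that $\psi$ has zero mean. Let
$\varphi$ be the potential in depth $h$. The maximum principle gives
$|\varphi|\le\|\psi\|_{L^\infty}$. For $-h\le y\le-1$ we therefore have
\[
\varphi=\sum_kc_k\cosh(k(y+h))e^{ikx},\qquad
|c_k|\le2e^{-|k|(h-1)}\|\psi\|_{L^\infty}.
\]
The function $\varphi^-=\frac12\sum_{k\ne0}c_ke^{-|k|(y+h)}e^{ikx}$ is harmonic for
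$y\ge-h$. On $|y|\le1$ its derivatives of any order $j$ are bounded by
$C_je^{-2h}\|\psi\|_{L^\infty}$. The difference $\varphi-\varphi^-$ extends to a
harmonic function in $y<\eta$ whose gradient decays as $y\to-\infty$. Hence
\[
G_h(\eta)\psi-G_\infty(\eta)\psi
=(\varphi^-_y-\eta_x\varphi^-_x)|_{y=\eta}-G_\infty(\eta)\big(\varphi^-|_{y=\eta}\big).
\]
The lemma follows from (P2) for infinite depth. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
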